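\documentclass[a4paper,11pt]{amsart}
\usepackage[scale=0.74,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\gE}{\gamma_{\mathrm E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\begin{document}
\title[Exact asymptotics for the Cauchy directed polymer]{Exact high temperature asymptotics for the free energy of the Cauchy directed polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}
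\begin{abstract}
We consider the directed polymer on $\Z^{1+1}$ whose underlying walk is attracted to a $1$-stable law and has a recurrent symmetrization. With no further assumption on the walk, we prove that the free energy has an exact equivalent at high temperature:
\[
\lim_{\beta\to0}D^{-1}\big(\sigma(\beta)^{-2}\big)\,p(\beta)=-\mathfrak c .
\]
Here $D$ is the overlap of two independent walks, $\sigma(\beta)^2$ is the variance of a normalized site weight, and $\mathfrak c\in(0,\infty)$ depends only on the skewness of the stable law. Earlier estimates were on the logarithmic scale, and the upper bound required local regularity and centering assumptions.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the free energy of the Cauchy directed polymer, which is the marginal case among long-range directed polymers on $\Z^{1+1}$. It sharpens the results of Wei \cite{Wei}. Background can be found in \cite{Com17} for the nearest-neighbor model and in \cite{Com07,Wei16} for the long-range one.

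\subsection{The model}\label{s:model}
Let $S$ be a random walk on $\Z$ with law $\bP$, started at $0$ unless stated otherwise. We assume that, as $k\to\infty$,
\begin{equation}\label{tail}
\bP(|S_1|>k)\sim L(k)/k,\qquad \bP(S_1>k)/\bP(|S_1|>k)\to(1+\varsigma)/2,
\end{equation}
where $L$ is slowly varying and $\varsigma\in[-1,1]$. Equivalently, there are sequences $a_n,b_n$ such that
\[
\frac{S_n-b_n}{a_n}\overset{d}{\to}G,\qquad \bE[e^{ikG}]=\exp\Big(-|k|-\frac{2i\varsigma}{\pi}k\log|k|\Big).
\]
We take $a_n$ and $b_n$ to be integers, with $a_n$ positive and nondecreasing. The sequence $a_n$ is regularly varying with index $1$.

The environment $(\omega_{n,x})$, with law $\PP$, is i.i.d.\ with mean $0$ and variance $1$, and $\lambda(\beta):=\log\E[e^{\beta\omega_{1,0}}]$ is finite near $0$. For small $\beta>0$ we set
\[
\zeta_{n,x}:=e^{\beta\omega_{n,x}-\lambda(\beta)},\qquad \sigma^2=\sigma(\beta)^2:=\Var(\zeta_{1,0})=e^{\lambda(2\beta)-2\lambda(\beta)}-1\sim\beta^2 .
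\]
The normalized partition function and the free energy are
\[
\hat Z_n(x):=\bE\Big[\prod_{i=1}^n\zeta_{i,x+S_i}\Big],\qquad p(\beta):=\lim_{n\to\infty}\frac1n\log\hat Z_n(0).
\]
The limit exists almost surely, is non-random and is at most $0$; see \cite[Proposition 3.1]{Com07} and \cite[Section 1.1]{Wei}.

Write $q_n(x):=\bP(S_n=x)$, let $\tilde S$ be an independent copy of $S$, and put
\[
u_n:=\bP^{\otimes2}(S_n=\tilde S_n),\qquad D(n):=\sum_{i=1}^nu_i,\qquad D^{-1}(x):=\max\{n:D(n)\le x\}.
\]
Throughout the paper $S-\tilde S$ is recurrent, that is, $D(n)\to\infty$. Reflecting the walk, or mapping its lattice affinely onto $\Z$, changes neither $p(\beta)$ nor $D$. We may and do assume that $\varsigma\ge0$ and that $S_1$ has maximal span $1$.

Wei \cite[Theorems 1.3 and 1.4]{Wei} proved that for small $\epsilon>0$ and all sufficiently small $\beta$,
\begin{equation}\label{wei}
D^{-1}\big((1+\epsilon)\beta^{-2}\big)^{-1-\epsilon}\le -p(\beta)\le D^{-1}\big((1-\epsilon)\beta^{-2}\big)^{-1+\epsilon}.
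\end{equation}
The first inequality was obtained when $b_n\equiv0$ and $\bP(S_1=\pm k)\sim\frac{1\pm\varsigma}2L(k)k^{-2}$, and the general case was left open. Junk and Lacoin \cite{JL} later showed that $p(\beta)<0$ for all $\beta>0$ whenever $S-\tilde S$ is recurrent, $S_1$ has a moment of some positive order and $\lambda$ is finite everywhere. Their result gives no rate.

More is known for the simple random walk. On $\Z^{1+1}$, Nakashima \cite{Nak} found an exact equivalent of $p(\beta)$. On $\Z^{2+1}$, which is marginal like our model, the analogue of \eqref{wei} is due to Berger and Lacoin \cite{BL}, after \cite{Lac10}. It has been improved to $-p(\beta)\asymp e^{-\pi/\sigma^2}$ by Berger, Caravenna and Turchi \cite{BCT} and by Berger and Nakajima \cite{BN}. Convergence of the ratio of the two sides is \cite[Conjecture 1]{BN}. We are not aware of an exact equivalent for any marginal directed polymer on a Euclidean lattice.

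\subsection{Main results}
From now on,
\[
N=N(\beta):=D^{-1}(\sigma^{-2}),\qquad a:=a_N,\qquad b:=b_N,
\]
and $\gE$ is Euler's constant. Our main theorem is the Cauchy counterpart of the conjecture just mentioned.

\begin{theorem}\label{t:main}
Assume \eqref{tail} and that $S-\tilde S$ is recurrent. Then
\[
\lim_{\beta\to0}N(\beta)\,p(\beta)=-\mathfrak c(\varsigma),
\]
where $\mathfrak c(\varsigma)\in(0,e^{-\gE}]$ depends on the walk and the environment only through $\varsigma$.
\end{theorem}

In particular, \eqref{wei} holds without the two additional assumptions. The constant is defined through a scaling limit. For integers $T\ge0$, let
\[
W_T:=\frac1a\sum_{x=0}^{a-1}\hat Z_{NT}(x).
\]
The next three theorems have the same hypotheses as Theorem \ref{t:main}.

\begin{theorem}\label{t:limit}
As $\beta\to0$, $W_T$ converges in distribution to a random variable $\cW_T$ whose law depends only on $T$ and $\varsigma$. The function
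\[
\Lambda(\theta):=\limsup_{T\to\infty}\frac1T\log\E[\cW_T^\theta],\qquad\theta\in(0,1),
\]
is continuous and satisfies $-(1-\theta)e^{-\gE}\le\Lambda(\theta)\le0$.
\end{theorem}

We then bound the free energy from above.

\begin{theorem}\label{t:upper}
We have $\limsup_{\beta\to0}Np(\beta)\le2\Lambda(1/2)$ and $\limsup_{\beta\to0}Np(\beta)<0$.
\end{theorem}

The lower bound matches it.

\begin{theorem}\label{t:lower}
We have $\liminf_{\beta\to0}Np(\beta)\ge2\Lambda(1/2)$.
\end{theorem}

Theorem \ref{t:main} follows, with $\mathfrak c(\varsigma)=-2\Lambda(1/2)$.

If $\kappa_3,\kappa_4$ denote the third and fourth cumulants of $\omega_{1,0}$, then $\sigma^{-2}=\beta^{-2}-\kappa_3\beta^{-1}+\kappa_3^2-\frac7{12}\kappa_4-\frac12+o(1)$. This gives the following explicit form.

\begin{corollary}\label{cor}
If in addition $D(n)=c^{-1}(\log n+c')+o(1)$, then as $\beta\to0$,
\[
p(\beta)\sim-\mathfrak c(\varsigma)\exp\Big(-\frac c{\beta^2}+\frac{c\kappa_3}\beta+c'+c\Big(\frac12+\frac7{12}\kappa_4-\kappa_3^2\Big)\Big).
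\]
\end{corollary}

For example, let $q_1(0)=1/2$ and $q_1(x)=2/(\pi x)^2$ for odd $x$. The characteristic function is $1-|k|/\pi$ on $[-\pi,\pi]$, so $u_n=1/(2n+1)$. In a Gaussian environment we get $p(\beta)\sim-4e^{\gE-1}\mathfrak c(0)\,e^{-2/\beta^2}$.

\subsection{Organization and discussion}
Section \ref{s:limit} contains the proof of Theorem \ref{t:limit}. The time scale $N$ corresponds to the critical window in which the planar polymer converges to the stochastic heat flow \cite{CSZ23}; the regime below this window was studied in \cite{CSZ17}. We use a Lindeberg replacement of short time slices, an idea of Tsai \cite{Tsai}, and apply it directly to two discrete models. The renewal form of the second moment comes from \cite{CSZ19}. For higher moments we sum collision diagrams over their time variables, as in \cite{CZ}, using a Hilbert-type inequality in the spirit of \cite{DFT,GQT}.

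Section \ref{s:upper} contains the proof of Theorem \ref{t:upper}. It uses fractional moments and coarse-graining, as in \cite{CV,Lac10,Wei}. Strict negativity comes from a change of measure whose test variable is a sum over time strips, following \cite{BCT}.

Section \ref{s:lower} contains the proof of Theorem \ref{t:lower}, and explains the exponent $1/2$. Boxes with partition function larger than $z$ have some density $\rho$. Jumping to one of them costs a factor of about $\rho^2$, so the net gain is $(z^{1/2}\rho)^2$. Optimizing over $z$ produces the moment of order $1/2$. This resembles the rare-stretch strategy for copolymers \cite{BG}, whose fractional moment counterpart appears in \cite{Ton}. To iterate the jump we use oriented percolation, as in \cite{Lac10}, and we borrow from \cite{BN} the idea of carrying an energy bound along open paths.

We do not know the numerical value of $\mathfrak c(\varsigma)$. Our lower bound relies on long jumps, so it does not settle the planar conjecture of \cite{BN}.

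\section{Proof of Theorem \ref{t:limit}}\label{s:limit}
Constants $c,C>0$ may depend on the walk, on the law of $\omega$ and on fixed exponents. Other dependences are shown by subscripts. The limit $\beta\to0$ is always taken first: ``small $\beta$'' and $o(1)$ refer to this limit with the other parameters fixed.

We measure time in units of $N$ and space in units of $a$. Times $r,s,t$ of the discrete model belong to $N^{-1}\Z_+$. Put $X_t:=(S_{Nt}-tb)/a$ and $B_y:=[y,y+1)$. The \emph{cell} of the site $x$ at time $t$ is $a^{-1}(x-tb+[0,1))$. If $v$ is in the cell of $x$ at time $s$ and $v'$ is in the cell of $y$ at time $t\ge s$, define
\[
Z_{s,t}(v,v'):=a\,\bE\Big[\prod_{Ns<n\le Nt}\zeta_{n,S_n}\,\one_{\{S_{Nt}=y\}}\,\Big|\,S_{Ns}=x\Big],\qquad P_{s,t}:=\E Z_{s,t}.
\]
These are integral kernels on $\R$. We write $\mu Z$ and $Z\phi$ for their left and right actions, and $Z(\mu,\phi):=\int(\mu Z)\phi$. The functions $\mu,\phi$ are always nonnegative. Then $Z_{r,s}Z_{s,t}=Z_{r,t}$, the kernel $P_{s,t}$ is doubly stochastic, and $W_T=Z_{0,T}(\one_{B_0},1)$. The law of $Z$ is invariant under time shifts in $\Z_+$ and space shifts in $a^{-1}\Z$.

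We need some standard facts about the walk. If $t$ converges to $t_0$ as $\beta\to0$, then $X_t$ converges in law to $t_0G+\mathsf b_{t_0}$, where $\mathsf b_t:=\frac{2\varsigma}\pi t\log t$. Let $g_t$ be the density of $tG+\mathsf b_t$, and let $G_t(v,v'):=g_t(v'-v)$. By the tail behavior of stable densities \cite[Section 14]{Sato},
\begin{equation}\label{g}
g_t(v)\le Ct\,(t+|v-\mathsf b_t|)^{-2},\qquad g_1(v)\ge cv^{-2}\ \text{ for large }v>0 .
\end{equation}
Etemadi's maximal inequality then gives
\begin{equation}\label{max}
\bP\big(\max\nolimits_{t\le1}|X_t|>R\big)\le C/R+o(1),\qquad R\ge1 .
\end{equation}
Potter's bounds and Gnedenko's local limit theorem \cite[Theorems 1.5.6 and 8.4.1]{BGT} give, for $\epsilon>0$,
\begin{gather}
a/a_n\le C_\epsilon\max\{1,(n/N)^{-1-\epsilon}\},\qquad \bar q_n:=\max_xq_n(x)\le C/a_{n+1},\qquad u_n\sim1/(2\pi a_n),\label{potter}\\
\sup_{v,v'}|P_{s,t}(v,v')-G_{t-s}(v,v')|=o(1)\quad\text{uniformly for $t-s$ in compact subsets of }(0,\infty).\label{llt}
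\end{gather}
For $\kappa\in(0,1)$ and small $\beta$ we also have
\begin{equation}\label{mom}
\sup_n\bE\Big|\frac{S_n-b_n}{a_n}\Big|^\kappa<\infty,\qquad\max_{t\le T}\bE|X_t|^\kappa\le C_T,\qquad\bE[1\wedge X_t^2]\le Ct .
\end{equation}
Indeed, Potter's bounds give $n(1-|\bE e^{ikS_1/a_n}|^2)\le C|k|^{\kappa'}$ for $|k|\le1$ and $\kappa'<1$. By the truncation inequality, $\bP^{\otimes2}(|S_n-\tilde S_n|>Ra_n)\le CR^{-\kappa'}$. The first two bounds follow by desymmetrization and tightness. The third holds because $\bE e^{ikX_t}=e^{t\Psi_\beta(k)}$ with $\Psi_\beta$ uniformly bounded on $[-1,1]$.

Finally, let $\theta\in(1/2,1)$ and $\kappa\in(\frac{1-\theta}\theta,1)$. By H\"older's inequality, every $\mathsf p:\Z\to[0,\infty)$ satisfies
\begin{equation}\label{holder}
\sum_{|y-y_0|\ge Y}\mathsf p(y)^\theta\le C(1+Y)^{-c}\Big(\sum_y(1+|y-y_0|)^\kappa\,\mathsf p(y)\Big)^\theta,\qquad y_0\in\R,\ Y\ge0 .
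\end{equation}

We now turn to the second moment. Let $q^2$ denote the function $(n,x)\mapsto q_n(x)^2\one_{\{n\ge1\}}$. Using convolution in time and space, set
\[
U(n,x):=\sum_{j\ge0}\sigma^{2(j+1)}(q^2)^{*j}(n,x),\qquad \cU_\beta:=\frac Na\sum_{n,x}U(n,x)\,\delta_{(n/N,\,(x-nb/N)/a)},
\]
together with $U(n):=\sum_xU(n,x)$ and $\bar U(n):=\sum_{m\le n}U(m)$. Expand $\prod_n(1+\sigma^2\one_{\{S_n=\tilde S_n\}})$ and fix the first and the last selected collision. This gives
\begin{equation}\label{var}
\Var Z_{s,t}(\mu,\phi)=\frac1N\sum_{s<r\le t}\int_{\tau\le t-r}\cU_\beta(d\tau,dy)\int(\mu P_{s,r})(v)^2\,(P_{r+\tau,t}\phi)(v+y)^2\,dv .
\end{equation}

\begin{lemma}\label{l:U}
{\rm(i)} For $\alpha>e^{-\gE}$, $\int e^{-\alpha\tau}d\cU_\beta\to2\pi/(\gE+\log\alpha)$ as $\beta\to0$.

{\rm(ii)} The measures $e^{-\tau}\cU_\beta$ converge weakly to $e^{-\tau}\cU$, where $\cU$ depends only on $\varsigma$ and has infinite mass. Moreover, $(\tau+|y|)^4e^{-\tau}\,\cU(d\tau,dy)\le C\,d\tau\,dy$.

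{\rm(iii)} For small $\beta$ and all $n$, $\bar U(n)\le Ce^{n/N}a/N$ and $n^2U(n)\le Ce^{n/N}a$.
\end{lemma}

We measure regularity in two ways. With $I$ ranging over intervals, let
\[
\|\mu\|_*:=\|\mu\|_1+\sup_{|I|\le1}|I|^{-23/24}\int_I\mu,\qquad Q_s(\mu):=\max_{0<r\le1}r^{1/4}\|\mu P_{s,s+r}\|_2^2 .
\]
For integer $s$ the second quantity does not depend on $s$, and we denote it by $Q(\mu)$.

\begin{lemma}\label{l:smooth}
If $0\le t-s\le1$, then $\|\mu P_{s,t}\|_\infty$ and $\|P_{s,t}\mu\|_\infty$ are at most $C\|\mu\|_*(t-s+1/N)^{-1/12}$. In particular, $Q_s(\mu)\le C\|\mu\|_1\|\mu\|_*$.
\end{lemma}

For $\eta\in(0,1)$, let $\chi$ be $0$ on $(-\infty,\eta]$, $1$ on $[2\eta,\infty)$ and affine in between. A truncated continuum version of \eqref{var} is
\[
\mathcal V^\eta_\delta(\mu,\phi):=\int dr\int\cU(d\tau,dy)\,\chi(r)\chi(\delta-r-\tau)\int(\mu G_r)(v)^2(G_{\delta-r-\tau}\phi)(v+y)^2\,dv .
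\]

\begin{lemma}\label{l:var}
Fix $\delta\in(0,1]$, $A\ge1$ and $\eta$. Uniformly over $t-s\le1$ with $|t-s-\delta|\le1/N$, and over $\mu,\phi$ with $\|\mu\|_1,Q_s(\mu),\|\phi\|_*\le A$,
\[
|\Var Z_{s,t}(\mu,\phi)-\mathcal V^\eta_\delta(\mu,\phi)|\le CA^3\eta^{1/2}+o(1).
\]
\end{lemma}

\begin{lemma}\label{l:mom}
Fix an integer $h\ge2$. The following hold for small $\beta$ and all $s\le t$, with $\delta:=t-s$.

{\rm(i)} If $|I|\le1$, then $\E[Z_{s,t}(\one_I,1)^h]$ and $\E[Z_{s,t}(1,\one_I)^h]$ are at most $Ce^{C\delta}|I|^{h-1/2}$.

{\rm(ii)} Suppose that $\delta\ge N^{-1/3}$, and that for $s<r\le t$,
\[
\|\mu P_{s,r}\|_\infty\le A_1(r-s)^{-1/12},\qquad\|P_{r,t}\phi\|_\infty\le A_2(t-r+1/N)^{-1/12}.
\]
Then $\E[(Z_{s,t}(\mu,\phi)-P_{s,t}(\mu,\phi))^4]\le Ce^{C\delta}\|\mu\|_1^2A_1^2A_2^4\,\delta^{3/2}$.
\end{lemma}

\begin{lemma}\label{l:reg}
For small $\beta$, $\E\|\one_{B_0}\cdot(Z_{0,T}1)\|_*\le Ce^{CT}$. If $J$ is a bounded interval and $t-s\le T$, then $\E\|Z_{s,t}\one_J\|_*^3$ and $\E\|\one_JZ_{s,t}\|_*^3$ are at most $C_{T,J}$.
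\end{lemma}

We derive the theorem first, and prove the lemmas in the subsections that follow.

\begin{proof}[Proof of Theorem \ref{t:limit}]
Take two independent models with the same $\varsigma$, and mark the second by primes. Both $\beta$ and $\beta'$ tend to $0$. Fix $T\ge1$, a bounded interval $J$, and a function $F$ that is bounded together with its first three derivatives. For an integer $k\ge2T$, let $\delta:=T/k$, $t_i:=\lfloor Ni\delta\rfloor/N$ and $Z_i:=Z_{t_{i-1},t_i}$. Define $Z_i'$ in the same way, and put
\[
H_i:=(Z_1'\cdots Z_i'Z_{i+1}\cdots Z_k)(\one_{B_0},\one_J).
\]
Fix $i$. With $\mu:=\one_{B_0}Z'_1\cdots Z'_{i-1}$ and $\phi:=Z_{i+1}\cdots Z_k\one_J$, we have $H_{i-1}=Z_i(\mu,\phi)$ and $H_i=Z_i'(\mu,\phi)$. The four objects $\mu,\phi,Z_i,Z_i'$ are independent.

Let $m,V$ be the mean and variance of $H_{i-1}$ given $(\mu,\phi)$, and let $m',V'$ be those of $H_i$. By Taylor's formula and Lemmas \ref{l:smooth} and \ref{l:mom}(ii),
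\[
\big|\E[F(H_{i-1})\,|\,\mu,\phi]-F(m)-\tfrac12F''(m)V\big|\le C_F\,\delta^{9/8}\|\mu\|_*^3\|\phi\|_*^3,
\]
and likewise for $H_i$. On the event $\{\|\mu\|_*,\|\phi\|_*\le A\}$, \eqref{llt} shows that $m-m'\to0$ uniformly. On the same event $V$ and $V'$ are bounded and $V-V'\to0$ uniformly, because $\eta$ is arbitrary in Lemma \ref{l:var}. By Lemma \ref{l:reg}, the complementary event has probability at most $C_{T,J}A^{-3}$. Letting $A\to\infty$ and using Lemma \ref{l:reg} again, we get
\[
\limsup_{\beta,\beta'\to0}|\E F(H_{i-1})-\E F(H_i)|\le C_{F,T,J}\,\delta^{9/8}.
\]
Summing over $i$ and letting $k\to\infty$ shows that $\E F(H_0)-\E F(H_k)\to0$.

By tightness of $X_T$, $\E|W_T-H_0|$ is uniformly small when $J$ is large, and so is $\E|W_T'-H_k|$. Hence $\E F(W_T)-\E F(W_T')\to0$. The variables $W_T$ have mean one, so they are tight, and all subsequential limits in both models have the same law. This proves convergence and universality. By uniform integrability,
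\begin{equation}\label{fracconv}
\E[W_T^\theta]\to\E[\cW_T^\theta],\qquad\theta\in(0,1).
\end{equation}

By \eqref{var} and Lemma \ref{l:U}(i), $\E[W_T^2]\le1+C_\alpha Te^{\alpha T}$ for $\alpha>e^{-\gE}$ and small $\beta$. H\"older's inequality gives $\E[W_T^2]^{-(1-\theta)}\le\E[W_T^\theta]\le1$, and the bounds on $\Lambda$ follow. As a finite upper limit of convex functions, $\Lambda$ is convex, hence continuous on $(0,1)$.
\end{proof}

\subsection{Proof of Lemma \ref{l:U}}
We have $0\le\sigma^{-2}-D(N)\le u_{N+1}\le C/a$. By \eqref{potter} and dominated convergence,
\[
\frac aN\Big(\sigma^{-2}-\sum_{n\ge1}e^{-\alpha n/N}u_n\Big)\to\frac1{2\pi}\int_0^\infty\big(\one_{\{t\le1\}}-e^{-\alpha t}\big)\frac{dt}t=\frac{\gE+\log\alpha}{2\pi}.
\]
When the left side is positive, its inverse is $\int e^{-\alpha\tau}d\cU_\beta$. This proves (i) and the first bound of (iii). Let $\vartheta_\beta$ and $\vartheta>0$ denote the two sides for $\alpha=1$.

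Write $w=(\tau,y)$ and $|w|=\tau+|y|$. Summing a geometric series shows that the Fourier transform of $e^{-\tau}\cU_\beta$ at $\xi\in\R^2$ is the inverse of
\[
\vartheta_\beta+\frac1N\sum_{t>0}e^{-t}\,\bE\big[a\,q_{Nt}(S_{Nt})\big(1-e^{i\xi\cdot(t,X_t)}\big)\big].
\]
By \eqref{potter} and \eqref{mom}, the summand is $O(t^{-3/4})$ for $t\le1$ and $O(e^{-t})$ for $t\ge1$, locally uniformly in $\xi$. By \eqref{llt} the expression therefore tends to
\[
\vartheta+\int(1-e^{i\xi\cdot w})\varpi(w)\,dw,\qquad\varpi(w):=e^{-\tau}g_\tau(y)^2 .
\]
This limit is continuous in $\xi$ and its real part is at least $\vartheta$. L\'evy's continuity theorem gives the weak convergence. Applying (i) with a smaller $\alpha$ gives uniform integrability, so $\int e^{-\alpha\tau}d\cU=2\pi/(\gE+\log\alpha)$. Letting $\alpha\downarrow e^{-\gE}$ shows that $\cU$ has infinite mass.

For the density bound, \eqref{g} yields
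\[
|w|^j\varpi(w)\le Ce^{-\tau}(1+|\log\tau|)^j\,\tau^2(\tau+|y-\mathsf b_\tau|)^{j-4}.
\]
Hence $|w|^j\varpi\in L^{4/(4-j)}$ for $j=1,2,3,4$. Let $\varpi_\eta:=\varpi\one_{\{\tau>\eta\}}$ and
\[
\mathcal M_\eta:=\sum_{k\ge0}(\vartheta+\|\varpi_\eta\|_1)^{-k-1}\varpi_\eta^{*k}.
\]
This measure has mass $1/\vartheta$, and its Fourier transform shows that it converges weakly to $e^{-\tau}\cU$ as $\eta\to0$. Expand the right side of $|w_1+\dots+w_k|^4\le(|w_1|+\dots+|w_k|)^4$, and sum over the convolution factors that receive no power. We obtain
\[
|w|^4\mathcal M_\eta\le24\sum_{l=1}^4\ \sum_{\substack{j_1+\dots+j_l=4\\ j_i\ge1}}\mathcal M_\eta^{*(l+1)}*(|w|^{j_1}\varpi_\eta)*\dots*(|w|^{j_l}\varpi_\eta).
\]
Since $\sum_ij_i/4=1$, Young's inequality bounds the right side in $L^\infty$, uniformly in $\eta$. This completes (ii).

Finally, let $\tilde U(n):=e^{-n/N}U(n)$ and $\tilde u(n):=e^{-n/N}u_n\one_{\{n\ge1\}}$. The same expansion, in time only, gives
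\[
n^2\tilde U=\tilde U^{*2}*(n^2\tilde u)+2\,\tilde U^{*3}*(n\tilde u)^{*2}.
\]
By (i), $\|\tilde U\|_1\le Ca/N$. By \eqref{potter}, $\|n^2\tilde u\|_\infty\le CN^2/a$ and $\|n\tilde u\|_2^2\le CN^3/a^2$. Thus $n^2\tilde U(n)\le Ca$.\qed

\subsection{Proofs of Lemmas \ref{l:smooth} and \ref{l:var}}
\begin{proof}[Proof of Lemma \ref{l:smooth}]
Let $n:=N(t-s)$ and $\varrho:=a_{n\vee1}/a\le1$. If $n\ge2$, split the walk into two pieces with $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$ steps. On $\{S_n=x\}$, one piece deviates from its centering by at least $|x-b_{n_1}-b_{n_2}|/2$, and given that piece the other must take a prescribed value. By \eqref{potter} and \eqref{mom}, there is thus a number $v_0$ such that
\[
P_{s,t}(v,v')\le C\varrho^{-1}\big(1+|v'-v-v_0|/\varrho\big)^{-\kappa}.
\]
For $n\le1$ this bound is immediate from \eqref{mom}.

Take $\kappa>1/2$. Where $|v'-v-v_0|>1/\varrho$, the kernel is bounded. Cut the remaining range into $O(\varrho^{-2})$ intervals of length $\varrho$. Both norms are then at most
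\[
C\|\mu\|_1+C\|\mu\|_*\,\varrho^{-1/24}\sum_{1\le i\le\varrho^{-2}}i^{-\kappa}\le C\|\mu\|_*\,\varrho^{-1/24-2(1-\kappa)}.
\]
We conclude by taking $\kappa$ close to $1$ and using \eqref{potter}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:var}]
By Lemma \ref{l:smooth}, the integral over $v$ in \eqref{var} is at most
\[
CA^3(r-s)^{-1/4}(t-r-\tau+1/N)^{-1/6}\le CA^3\min\{r-s,\ t-r-\tau+1/N\}^{-5/12}.
\]
Moreover $\cU_\beta(\tau\le1)\le C$. Inserting the factor $\chi(r-s)\chi(t-r-\tau)$ in \eqref{var} therefore changes it by at most $CA^3\eta^{1/2}+o(1)$.

For durations in $[\eta,1]$, \eqref{llt} gives $\|(\mu P)^2-(\mu G)^2\|_1=o(1)$ and $\|(P\phi)^2-(G\phi)^2\|_\infty=o(1)$. So we may replace $P$ by $G$. The resulting integrand, as a function of $(r-s,t-s,\tau,y)$, is bounded and uniformly continuous, with bound and modulus depending only on $A$ and $\eta$. This holds because $g_r(v)$ is bounded and uniformly continuous on $[\eta,1]\times\R$. Weak convergence is uniform on such families of functions, and Lemma \ref{l:U}(ii) finishes the proof.
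\end{proof}

\subsection{Proofs of Lemmas \ref{l:mom} and \ref{l:reg}}
\begin{proof}[Proof of Lemma \ref{l:mom}]
We use unscaled time, counted from $Ns$, and put $M:=N\delta$. By homogeneity we may take $\|\mu\|_1=1$, with $\mu=\one_I/|I|$ in part (i). Let $S^1,\dots,S^h$ be independent walks whose initial law is given by the cell masses of $\mu$.

\smallskip
\emph{Step 1: diagrams.} For a pair $e=\{i,j\}$, let $\one_{e,n}$ be the indicator of the collision $S^i_n=S^j_n$. Note that $\lambda(k\beta)-k\lambda(\beta)=\binom k2\sigma^2+O(\sigma^3)$. Hence, for $\mathsf A\subset\{1,\dots,h\}$,
\begin{equation}\label{onestep}
\Big|\E\prod_{j\in\mathsf A}\zeta_{n,S_n^j}-1-\sigma^2\sum_{e\subset\mathsf A}\one_{e,n}\Big|\le C_*\sigma^3\sum_{e\ne e'}\one_{e,n}\one_{e',n}
\end{equation}
for a constant $C_*$; the left side vanishes if at most one pair collides. Expand the product over $n$. We read a term $\one_{e,n}\one_{e',n}$ as a collision of $e$ followed, at the same time, by one of $e'$. We then group consecutive collisions of the same pair into \emph{stretches}.

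A \emph{diagram} thus consists of $k\ge1$ stretches with labels $e_1,\dots,e_k$, where $e_i\ne e_{i+1}$. Stretch $i$ is a strictly increasing sequence of times from $s_i$ to $t_i\le M$. With $t_0:=0$, its length is $l_i:=t_i-s_i\ge0$ and the gap before it is $d_i:=s_i-t_{i-1}\ge0$. Put $\mathfrak m(0):=C_*/\sigma$, and $\mathfrak m(d):=1$ for $d\ge1$. The weight of a diagram has a factor $\sigma^2$ for each collision, times $\prod_{i\ge2}\mathfrak m(d_i)$.

By \eqref{onestep}, $\E[Z_{s,t}(\mu,1)^h]-1$ is at most the sum over diagrams of the weight times the probability that all the collisions occur. We allow collisions at time $0$ here. The bound then also covers $Z_{s,t}(1,\mu)$, by time reversal.

Let $i\ge2$ and choose $j\in e_i\setminus e_{i-1}$. The first $i-1$ stretches do not involve $S^j$ after time $t_{i-2}$. Given that they occur, the first collision of stretch $i$ therefore has probability at most
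\[
\bar q_{s_i-t_{i-2}}=\bar q_{d_{i-1}+l_{i-1}+d_i}.
\]
By the Markov property, summing over the inside of stretch $i$, with all its factors $\sigma^2$, gives $U(l_i)$.

\smallskip
\emph{Step 2: a contraction.} Fix $\epsilon>0$. For a fixed integer $K$, \eqref{potter} gives
\[
D(Kn)-D(n)\sim\frac{\log K}{2\pi}\frac n{a_n},\qquad\sum_{m\ge1}e^{-m/n}u_m\le D(n)+\frac{Cn}{a_n}.
\]
Choose $K=K(\epsilon)$ large and put $n_1:=\lfloor N/K\rfloor$. For small $\beta$ we then have
\[
\sigma^{-2}-\sum_{m\ge1}e^{-m/n}u_m\ge\frac n{\epsilon a_n},\qquad1\le n\le n_1 .
\]
For large $n$ this follows from $\sigma^{-2}\ge D(Kn)$, and for bounded $n$ from $\sigma\to0$. Thus $\sum_me^{-m/n}U(m)\le\epsilon a_n/n$ for $n\le n_1$. Using this at $n\wedge n_1$, we get for all $n\ge1$
\begin{equation}\label{Ubar}
\bar U(n)\le C\epsilon\,\frac{a_n}n\,e^{2n/n_1},\qquad\sigma^{-1}\bar U(n)\le C\epsilon\,\frac{a_n}{\sqrt n}\,e^{2n/n_1},
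\end{equation}
with $C$ independent of $\epsilon$. The second bound follows from the first if $\sigma^2D(n)>1/2$, since then $\sigma^{-1}\le\sqrt{2n}$. Otherwise it follows from $\bar U(n)\le2\sigma^2$.

Define $\Gamma(m):=\sum_{l\ge0}U(l)\,\bar q_{m+l}\,e^{-4(m+l)/n_1}$. Split this sum into the ranges $n\le m+l+1<2n$ with $n=2^j(m+1)$. By \eqref{potter} and \eqref{Ubar},
\[
\Gamma(m)\le C\epsilon(m+1)^{-1},\qquad\sigma^{-1}\Gamma(m)\le C\epsilon(m+1)^{-1/2}.
\]
Let $f(d):=(1+d)^{-1/4}$. Since $\sum_{d'\ge1}f(d')/(1+d+d')\le Cf(d)$, we can fix $\epsilon$ so that
\begin{equation}\label{schur}
\binom h2\sum_{d'\ge0}\Gamma(d+d')\,\mathfrak m(d')f(d')\le\tfrac12f(d)\qquad\text{for all }d\ge0 .
\end{equation}

In a diagram the indices $d_{i-1}+l_{i-1}+d_i$ add up to at most $2M$. Inserting the exponential factors of $\Gamma$ therefore costs at most $e^{8M/n_1}\le e^{C\delta}$. Also $1\le f(d_k)/f(M)$, and the last stretch contributes at most $\bar U(M)\le Ce^\delta a/N$. Iterating \eqref{schur}, we find for fixed $j$ and $d_j$ that
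\begin{equation}\label{rest}
\sum_{k\ge j}\binom h2^{k-j}\sum U(l_k)\prod_{i=j+1}^kU(l_{i-1})\,\bar q_{d_{i-1}+l_{i-1}+d_i}\,\mathfrak m(d_i)\le Ce^{C\delta}\,\frac aN\,\frac{f(d_j)}{f(M)}.
\end{equation}
The inner sum is over $l_j,d_{j+1},\dots,d_k,l_k$ with $\sum_{i\ge j}(d_i+l_i)\le M$.

\smallskip
\emph{Step 3: proof of (i).} The first collision has probability at most $\min\{(a|I|)^{-1},\bar q_{d_1}\}$. By \eqref{rest} with $j=1$ and by \eqref{potter}, the sum over diagrams is at most
\[
Ce^{C\delta}\int_0^{\delta+1}r^{-1/4}\min\big\{|I|^{-1},\,1\vee r^{-5/4}\big\}\,dr\le Ce^{C\delta}|I|^{-1/2}.
\]

\emph{Step 4: proof of (ii).} Take $h=4$. The centered fourth moment is the expectation over the walks of
\[
\sum_{\mathsf A\subset\{1,2,3,4\}}(-1)^{|\mathsf A|}\prod_{n=1}^M\E\prod_{j\in\mathsf A}\zeta_{n,S_n^j},
\]
multiplied by the cell averages of $\phi$ at the four endpoints. Expand by \eqref{onestep}. The constant term and the diagrams with one stretch cancel exactly, because $\sum_{\mathsf A\supset e}(-1)^{|\mathsf A|}=0$. What remains is bounded by $16$ times the sum over diagrams with $k\ge2$ and $d_1\ge1$.

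The first collision of stretch $1$ has probability at most $A_1a^{-1}(d_1/N)^{-1/12}$. The same bound holds for the first collision of stretch $2$, given stretch $1$, since it involves a walk not used before. By the Markov property at $t_k$, the endpoints contribute at most $A_2^4((M-t_k+1)/N)^{-1/3}$.

Summing the product of these three factors over $d_1$, with the other gaps and lengths fixed, gives at most $CA_1^2A_2^4a^{-2}N\delta^{1/2}$. The sum over $l_1$ gives at most $Ce^\delta a/N$. By \eqref{rest} with $j=2$, the other variables contribute at most
\[
Ce^{C\delta}\frac aN\sum_{d=0}^M\mathfrak m(d)\frac{f(d)}{f(M)}\le Ce^{C\delta}\frac aN\big(M+\sigma^{-1}M^{1/4}\big)\le Ce^{C\delta}a\delta .
\]
In the last step we used $\sigma^{-2}\le N+1$ and $M\ge N^{2/3}$. The product of the three bounds gives (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:reg}]
Let $\mathsf p(y):=P_{s,t}(\one_{B_y},\one_J)$. For a dyadic interval $I\subset B_y$, H\"older's inequality and Lemma \ref{l:mom}(i) give
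\[
\E[Z_{s,t}(\one_I,\one_J)^{60}]\le\mathsf p(y)^{2/3}\,\E[Z_{s,t}(\one_I,1)^{178}]^{1/3}\le Ce^{CT}\mathsf p(y)^{2/3}|I|^{59}.
\]
Since $59-60\cdot\frac{23}{24}=\frac32>1$, we can sum over the dyadic subintervals of $B_y$:
\[
\E\sum_{I\subset B_y}\big(|I|^{-23/24}Z_{s,t}(\one_I,\one_J)\big)^{60}\le Ce^{CT}\mathsf p(y)^{2/3}.
\]
Dyadic intervals determine the supremum in $\|\cdot\|_*$ up to a factor $4$. Taking $J=\R$ and $y=0$ gives the first claim.

For bounded $J$, \eqref{mom} and \eqref{holder} give $\sum_y\mathsf p(y)^{2/3}\le C_{T,J}$. The moments of $\|Z_{s,t}\one_J\|_1=Z_{s,t}(1,\one_J)$ are bounded by Lemma \ref{l:mom}(i). This proves the bound for $Z_{s,t}\one_J$. Exchanging the two arguments of the kernel gives the one for $\one_JZ_{s,t}$.
\end{proof}

\section{Proof of Theorem \ref{t:upper}}\label{s:upper}
Fix $\theta\in(1/2,1)$. For integers $n\ge0$ and $\ell\ge1$, let
\[
\Phi_n(\mu):=\E[Z_{0,n}(\mu,1)^\theta],\qquad\nu_\ell:=\ell^{-1}\one_{[0,\ell)},\qquad A_n:=\Phi_n(\nu_1)=\E[W_n^\theta].
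\]
The variable $Z_{0,n}(\nu_\ell,1)$ is an average of finitely many $\hat Z_{Nn}(x)$, so
\begin{equation}\label{as}
n^{-1}\log Z_{0,n}(\nu_\ell,1)\to Np(\beta)\quad\text{a.s.\ as }n\to\infty .
\end{equation}
Markov's inequality then gives
\begin{equation}\label{frac}
Np(\beta)\le\liminf_{n\to\infty}\frac1{\theta n}\log\Phi_n(\nu_\ell).
\end{equation}

We use three lemmas. The first lets us restart the polymer from a uniform density.

\begin{lemma}\label{l:restart}
For every $\mu$, $\displaystyle\ \Phi_n(\mu)\le2\Phi_n(\nu_\ell)\sum_{y\in\Z}\Big(\int_{y\ell}^{(y+1)\ell}\mu\Big)^\theta$.
\end{lemma}

Given an integer $R\ge4$, call the $j$-th unit step of a path \emph{long} if $\max_{j-1\le t\le j}|X_t-X_{j-1}|>R$. For $n\ge T$, let $W_{n,T}^{\rm long}$ be the contribution to $W_n$ of the paths that have a long step among their first $T$ steps.

\begin{lemma}\label{l:long}
Fix $R$ and $T$. For small $\beta$, simultaneously for all $n\ge T$,
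\[
\E[(W_{n,T}^{\rm long})^\theta]\le CTR^{1-2\theta}\sum_{j=1}^TA_{j-1}A_{n-j}.
\]
\end{lemma}

\begin{lemma}\label{l:ext}
Let $\theta=3/4$ and $\epsilon>0$. There is an integer $T$ such that $\Phi_T(\nu_T)\le\epsilon$ for small $\beta$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:upper}]
A path from $B_0$ with no long step is in one of $2RT+1$ unit boxes at time $T$. By Lemmas \ref{l:restart} and \ref{l:long}, for $n\ge T$,
\begin{equation}\label{recursion}
A_n\le2(2RT+1)A_TA_{n-T}+CTR^{1-2\theta}\sum_{j=1}^TA_{j-1}A_{n-j}.
\end{equation}
Let $\alpha>\Lambda(\theta)$, so that $e^{-\alpha j}\E[\cW_j^\theta]$ decays exponentially in $j$. Choose $R:=\lceil T^{2/(2\theta-1)}\rceil$, so that $TR^{1-2\theta}\le1/T$. By \eqref{fracconv}, for $T$ large and then $\beta$ small,
\[
2(2RT+1)A_Te^{-\alpha T}+CTR^{1-2\theta}\sum_{j=1}^TA_{j-1}e^{-\alpha j}\le1 .
\]
By induction, \eqref{recursion} shows that $A_ne^{-\alpha n}$ is bounded in $n$. Then \eqref{frac} gives $Np(\beta)\le\alpha/\theta$. Letting $\alpha\downarrow\Lambda(\theta)$ and $\theta\downarrow1/2$ proves the first assertion.

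For the second, take $\theta=3/4$ and $T$ from Lemma \ref{l:ext}. Let $\xi_y:=Z_{0,T}(\nu_T,\one_{[yT,(y+1)T)})$ and $\mathsf p(y):=\E\xi_y$. For small $\beta$ we have $a_{NT}\le2Ta$. The first bound of \eqref{mom}, and \eqref{holder} with $y_0=(b_{NT}-Tb)/(Ta)$, then give $\sum_y\mathsf p(y)^{2/3}\le C$ with $C$ independent of $T$. Therefore
\[
\sum_y\E[\xi_y^{3/4}]\le\sum_y\min\{\epsilon,\mathsf p(y)^{3/4}\}\le\epsilon^{1/9}\sum_y\mathsf p(y)^{2/3}\le\frac14
\]
if $\epsilon$ is small. Lemma \ref{l:restart} with $\ell=T$ yields $\Phi_{nT}(\nu_T)\le2^{-n}$. By \eqref{frac}, $Np(\beta)\le-(\log2)/T$ for all small $\beta$.
\end{proof}

\subsection{Proofs of Lemmas \ref{l:restart} and \ref{l:long}}
\begin{proof}[Proof of Lemma \ref{l:restart}]
The functional $\Phi_n$ depends only on cell masses. It is monotone, concave, countably subadditive, homogeneous of degree $\theta$, and invariant under shifts in $a^{-1}\Z$. So it suffices to treat a probability density $\mu$ on $[0,\ell)$. Let $\bar\mu$ be the average of its translates by $j/a$, $0\le j<a\ell$. Then $\bar\mu$ is supported in $[0,2\ell)$ and has cell masses at most $1/(a\ell)$. Hence
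\[
\Phi_n(\mu)\le\Phi_n(\bar\mu)\le\Phi_n(\ell^{-1}\one_{[0,2\ell)})\le2\Phi_n(\nu_\ell).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:long}]
Consider the paths whose first long step is $j\le T$. They satisfy $|X_{j-1}|\le RT$. Given the environment up to time $j-1$, the mean mass that they bring to $B_y$ at time $j$ is at most $W_{j-1}\mathsf p(y)$, where
\[
\mathsf p(y):=\sup_{|v|\le RT}\bP\big(\max\nolimits_{t\le1}|X_t|>R,\ X_1\in B_y-v\big).
\]
By Lemma \ref{l:restart} and Jensen's inequality, the $\theta$-moment of their contribution to $W_n$ is at most $2A_{j-1}A_{n-j}\sum_y\mathsf p(y)^\theta$. It remains to bound this sum, which does not involve $n$.

We first show that $\mathsf p(y)\le CR^{-2}+o(1)$. If $B_y-v\subset[-R/2,R/2]$, the walk must leave $[-R,R]$ and then travel more than $R/2$; we apply the strong Markov property and \eqref{max}. Otherwise $B_y-v$ is at distance at least $R/4$ from $0$, and we apply \eqref{llt} and \eqref{g}. These last two estimates also give $\mathsf p(y)\le Cy^{-2}+o(1)$ for $|y|>2RT+2$.

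Next, $\mathsf p(y)\le\bP(|X_1-y|\le RT+1)$. By \eqref{mom} and \eqref{holder}, the tails of $\sum_y\mathsf p(y)^\theta$ are small uniformly in $\beta$. Consequently
\[
\limsup_{\beta\to0}\sum_y\mathsf p(y)^\theta\le C\big(RT\cdot R^{-2\theta}+(RT)^{1-2\theta}\big)\le CTR^{1-2\theta}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{l:ext}}
Fix $\epsilon\in(0,1)$, and choose $M>2$ with $\bP(|G|\ge M-2)<\epsilon$. For an integer $K$, polarizing \eqref{var} gives
\begin{equation}\label{cov}
\Cov\big(Z_{0,K}(\mu,1),Z_{0,K}(\mu',1)\big)=\frac1N\sum_{0<r\le K}\cU_\beta(\tau\le K-r)\int(\mu P_{0,r})(\mu'P_{0,r}).
\end{equation}
This is at most $V\|\mu\|_1\|\mu'\|_\infty$, where $V:=N^{-1}\sum_{0<r\le K}\cU_\beta(\tau\le K-r)$. As $\beta\to0$, $V$ tends to $\int_0^K\cU(\tau\le r)\,dr$. Since $\cU$ has infinite mass, we can fix $K$ so that $V\ge MK/\epsilon$ for small $\beta$.

Let $T:=kK$ with $k$ large, and put $W:=Z_{0,T}(\nu_T,1)$. For $1\le i\le k$, set $s_i:=(i-1)K$ and
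\[
Z_i:=Z_{s_i,s_i+K},\quad\mu_i:=\nu_TP_{0,s_i},\quad I_i:=\mathsf b_{s_i}+[-MT,MT],\quad Y_i:=Z_i(\one_{I_i},1)-2MT .
\]
The $Y_i$ are independent and centered, with $\E[Y_i^2]\le2MTV$. So $Y:=\sum_iY_i$ satisfies
\begin{equation}\label{null}
\PP(Y\ge kV/2)\le8MK/V\le8\epsilon .
\end{equation}
We now estimate the first two moments of $Y$ under the probability measure $W\,d\PP$.

First, $\E[WY_i]$ equals \eqref{cov} with $\mu=\mu_i$ and $\mu'=\one_{I_i}$. The integral there is the probability that a uniform point of $[0,T)$ lands in $I_i$ after two independent displacements, distributed as $X_{s_i}$ and $X_r-\tilde X_r$. For $k$ large and $\beta$ small, each of the events $|X_{s_i}-\mathsf b_{s_i}|>(M-2)T$ and $|X_r-\tilde X_r|>T$ has probability at most $\epsilon$, uniformly in $i$ and $r\le K$. Hence
\[
\E[WY_i]\ge(1-2\epsilon)V .
\]

Second, the kernel $\Gamma_i:=\E[Y_iZ_i]$ is nonnegative, since the weights of any two paths have nonnegative covariance. By \eqref{cov}, $\Gamma_i1\le V$. For $i<j$, independence gives
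\[
\E[WY_iY_j]=(\Gamma_iP_{s_i+K,s_j}\Gamma_j)(\mu_i,1)\le V^2 .
\]

Third, $\mu_i\le1/T$, so $\Var Z_i(\mu_i,1)\le V/T$. Lemma \ref{l:mom}(ii) gives $\E[Y_i^4]\le C_K(MT)^2$. By the Cauchy--Schwarz inequality, for $k$ large,
\[
\E[WY_i^2]=\E[Y_i^2]+\E\big[(Z_i(\mu_i,1)-1)Y_i^2\big]\le2MTV+C_KMT\sqrt{V/T}\le3MTV .
\]

The three estimates give $\E[W(Y-kV)^2]\le4\epsilon k^2V^2+3kMTV\le7\epsilon k^2V^2$. Hence $\E[W\one_{\{Y<kV/2\}}]\le28\epsilon$. Use H\"older's inequality and \eqref{null} on $\{Y\ge kV/2\}$, and Jensen's inequality on the complement. We get
\[
\E[W^{3/4}]\le(8\epsilon)^{1/4}+(28\epsilon)^{3/4}.
\]
Since $\epsilon$ is arbitrary, the lemma follows.\qed

\section{Proof of Theorem \ref{t:lower}}\label{s:lower}
Fix $\theta\in(1/2,2/3]$ and $\epsilon\in(0,1)$. For a large integer $T$, put $R:=\lceil e^{\epsilon T}\rceil$. For integers $s\le t$, let $Z^R_{s,t}$ be the kernel restricted to paths with no long step. We begin by choosing the height of the boxes that the polymer will aim for.

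\begin{lemma}\label{l:level}
There are arbitrarily large $T$ with the following property. For small $\beta$ there is $z\ge e^{-9T}$ such that $\rho:=\PP(Z^R_{0,T}(\one_{B_0},1)>z)$ satisfies
\[
\rho\ge e^{-9T},\qquad z^\theta\rho\ge e^{(\Lambda(\theta)-2\epsilon)T}.
\]
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda(\theta)$, $W^R:=Z^R_{0,T}(\one_{B_0},1)$ and $\epsilon_1:=\epsilon(2\theta-1)/4$. We have $\E[\cW_j^\theta]\le C_\epsilon e^{(\Lambda+\epsilon_1)j}$ for all $j$, and $\E[\cW_T^\theta]>e^{(\Lambda-\epsilon_1)T}$ for infinitely many $T$. For large such $T$ and small $\beta$, \eqref{fracconv} and Lemma \ref{l:long} give
\[
\E[(W^R)^\theta]\ge A_T-\E[(W_{T,T}^{\rm long})^\theta]\ge e^{(\Lambda-\epsilon_1)T}-C_\epsilon T^2e^{(\Lambda-3\epsilon_1)T}\ge e^{(\Lambda-\epsilon)T}\ge e^{-2T}.
\]
Now $\E[(W^R)^\theta]=\theta\int_0^\infty z^\theta\,\PP(W^R>z)\,dz/z$, and $\PP(W^R>z)\le1\wedge z^{-1}$. The range $|\log z|>9T$ contributes at most $3e^{-3T}$. So some $z$ with $|\log z|\le9T$ satisfies
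\[
z^\theta\rho\ge e^{(\Lambda-\epsilon)T}/(36T)\ge e^{(\Lambda-2\epsilon)T}\ge e^{-3T}.
\]
As $z^\theta\le e^{6T}$, we also get $\rho\ge e^{-9T}$.
\end{proof}

With these $T,z,\rho$, set
\[
K:=T^{10},\qquad\ell:=(2RT+4)\lceil4K/\rho\rceil,\qquad J_i:=[2i\ell,(2i+1)\ell).
\]
For large $T$ we have $T^{10}\le\ell\le e^{11T}$. The integer $\ell$ depends on $\beta$, but for given $T$ it takes finitely many values. It can therefore be treated as fixed when $\beta\to0$.

Call a probability density $\mu$ \emph{admissible} if $Q(\mu)\le e^{65T}$ and $\int_I\mu\le T^{-2}$ for every unit interval $I$.

\begin{proposition}\label{p:step}
Let $T$ be large and as in Lemma \ref{l:level}, and let $\beta$ be small. For every admissible $\mu$ supported in $J_0$, there is an event of probability at least $1-C/T$ on which there are admissible $\mu_1,\mu_2$, supported in $J_1,J_2$ respectively, such that
\[
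\mu Z_{0,T+1}\ge z\ell^{-2}\mu_i,\qquad i=1,2 .
\]
The event and the $\mu_i$ are measurable functions of $\mu$ and of the environment in the rescaled region $(0,T+1]\times[-\ell,6\ell]$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:lower}]
Consider the oriented graph with edges from $(n,i)$ to $(n+1,i+1)$ and $(n+1,i+2)$. We attach admissible densities to some of its sites, row by row. The site $(0,0)$ carries $\nu_\ell$.

If $(n,i)$ carries a density, apply Proposition \ref{p:step} to it, shifted by $n(T+1)$ in time and $2i\ell$ in space. If the event occurs, the site is open and passes the two new densities to its successors. Otherwise it is closed. A site that is offered two densities keeps the one from its left predecessor. Sites without a density are declared open and pass nothing on. By induction, a density $\mu$ carried in row $n$ satisfies $\nu_\ell Z_{0,n(T+1)}\ge(z\ell^{-2})^n\mu$.

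Condition on the environment up to time $n(T+1)$. Each site of row $n$ is then open with probability at least $1-C/T$, and sets of sites at distance at least $4$ are independent. By \cite{LSS}, such a family dominates i.i.d.\ Bernoulli variables whose parameter tends to $1$ as $T\to\infty$. Applying this row by row, we see that the open sites dominate independent oriented site percolation, which is supercritical for large $T$ \cite{Dur}.

Thus, with positive probability, there is an infinite open path from $(0,0)$. All its sites carry densities, so \eqref{as} gives $(T+1)Np(\beta)\ge\log(z\ell^{-2})$. For large $T$, Lemma \ref{l:level} yields
\[
z\ell^{-2}\ge e^{-3\epsilon T}(z^\theta\rho)^{1/\theta}\rho^{2-1/\theta}\ge\exp\Big(T\Big[\frac{\Lambda(\theta)-2\epsilon}\theta-9\Big(2-\frac1\theta\Big)-3\epsilon\Big]\Big).
\]
The bracket is negative, so it is a lower bound for $\liminf_{\beta\to0}Np(\beta)$. Let $\epsilon\downarrow0$ and $\theta\downarrow1/2$, and use the continuity of $\Lambda$.
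\end{proof}

\subsection{Proof of Proposition \ref{p:step}}
The polymer uses the time interval $(0,1]$ to jump to favorable boxes, and collects their weight during $(1,T+1]$. Let $\bar Z$ be the kernel $Z_{0,1}$ restricted to paths with $X_t\in[-\ell,6\ell]$ for all $t\le1$. Define the energy
\[
\cE(\mu):=\frac1N\sum_{0<r\le1}\|\mu P_{0,r}\|_2^2 .
\]
We need two second moment estimates, which are proved in the next subsection.

\begin{lemma}\label{l:jump}
There is $\ell_0$ such that the following holds for fixed $\ell\ge\ell_0$ and $A\ge1$, and for small $\beta$. If $\mu$ and $\phi$ are probability densities supported in $J_0$ and $J_1\cup J_2$ respectively, with $Q(\mu),\|\phi\|_*\le A$, then
\begin{gather*}
c\ell^{-2}\le\E Z_{0,1}(\mu,\phi)\le C\ell^{-2},\qquad\E(Z_{0,1}-\bar Z)(\mu,\phi)\le C\ell^{-3},\\
\Var Z_{0,1}(\mu,\phi)\le C\ell^{-4}\big(\cE(\mu)+\cE(\phi)+\cE(\mu)\cE(\phi)\big)+\ell^{-5}.
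\end{gather*}
The constants do not depend on $\ell$ or $A$.
\end{lemma}

\begin{lemma}\label{l:Q}
For small $\beta$, every probability density $\mu$ with $\cE(\mu)\le1$ and every integer $n\ge3$ satisfy $\E[Q(\mu Z_{0,n})]\le Ce^{2n}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:step}]
Fix $i\in\{1,2\}$.

\smallskip
\emph{Step 1: good boxes.} Cut $J_i$ into $\lceil4K/\rho\rceil$ intervals of length $2RT+4$. In each of them, take the box $B_y$ that starts at distance $RT+1$ from the left end, and put $\psi_y:=\one_{B_y}\cdot(Z^R_{1,T+1}1)$. The paths involved stay in disjoint intervals, so the $\psi_y$ are independent. Call the box \emph{good} if
\[
\|\psi_y\|_1>z\quad\text{and}\quad\|\psi_y\|_*\le e^{C_1T}z .
\]
Recall that $z,\rho\ge e^{-9T}$. By Lemma \ref{l:reg} and Markov's inequality, we can fix $C_1\ge65$, independent of $T$, so that each box is good with probability at least $\rho/2$. By Chebyshev's inequality, there are at least $K$ good boxes with probability at least $1-2/K$.

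Condition on the environment in $(1,T+1]$ and suppose that this happens. Let $y_1,\dots,y_K$ index the first $K$ good boxes, and put
\[
\phi_k:=\psi_{y_k}/\|\psi_{y_k}\|_1,\qquad\phi:=\frac1K\sum_k\phi_k,\qquad\xi_k:=\bar Z(\mu,\phi_k).
\]
Then $\|\phi_k\|_*$ and $\|\phi\|_*$ are at most $e^{C_1T}$.

\smallskip
\emph{Step 2: the jump.} Let $f$ be a probability density with $Q(f)\le Ce^{C_1T}$ and with mass at most $m$ on every unit interval, where $m\ge T^{-10}$. The times $r\le e^{-2C_1T}$ contribute at most $Ce^{-C_1T/2}\le m$ to $\cE(f)$. For the other times, \eqref{llt} and \eqref{g} give
\[
\|fP_{0,r}\|_2^2\le\|fG_r\|_\infty+o(1)\le Cm/r+o(1).
\]
Hence $\cE(f)\le CmT$ for small $\beta$. In view of Lemma \ref{l:smooth}, this applies to $\mu$, $\phi$ and $\phi_k$:
\begin{equation}\label{energies}
\cE(\mu)\le C/T,\qquad\cE(\phi)\le CT^{-9},\qquad\cE(\phi_k)\le CT .
\end{equation}

Apply Lemma \ref{l:jump} to $(\mu,\phi)$. Chebyshev's inequality for $Z_{0,1}$ and Markov's inequality for $Z_{0,1}-\bar Z$ show that, with probability at least $1-C/T$,
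\begin{equation}\label{total}
\sum_k\xi_k=K\bar Z(\mu,\phi)\ge c_1K\ell^{-2},
\end{equation}
where $c_1>0$ is a constant. The same lemma applied to $(\mu,\phi_k)$ gives $\E[\xi_k^2]\le CT\ell^{-4}$. By a union bound, with probability at least $1-CT^5/K$,
\begin{equation}\label{each}
\max_k\xi_k\le T^{-2}c_1K\ell^{-2}.
\end{equation}

\emph{Step 3: the new density.} On the events above, set
\[
\tilde\mu:=\sum_{k=1}^K\frac z{\|\psi_{y_k}\|_1}\big((\mu\bar Z)\one_{B_{y_k}}\big)Z^R_{1,T+1}\le\mu Z_{0,T+1},\qquad\mu_i:=\tilde\mu/\|\tilde\mu\|_1 .
\]
The $k$-th summand has mass $z\xi_k$. So \eqref{total} gives $\|\tilde\mu\|_1\ge z\ell^{-2}\ge e^{-31T}$. The summands are supported in $J_i$, at mutual distance larger than $1$. By \eqref{total} and \eqref{each}, $\mu_i$ therefore has mass at most $T^{-2}$ on every unit interval.

Finally, $Q$ is monotone and homogeneous of degree $2$, so $Q(\mu_i)\le e^{62T}Q(\mu Z_{0,T+1})$. We now drop the conditioning. By \eqref{energies} and Lemma \ref{l:Q}, the right side exceeds $e^{65T}$ with probability at most $Ce^{-T}$.

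The required event is that, for both values of $i$, there are $K$ good boxes, \eqref{total} and \eqref{each} hold, and $Q(\mu_i)\le e^{65T}$. It is defined through $\bar Z$ and $Z^R$ only, so it depends only on the stated region.
\end{proof}

\subsection{Proofs of Lemmas \ref{l:jump} and \ref{l:Q}}
\begin{proof}[Proof of Lemma \ref{l:jump}]
For $v\in J_0$ and $v'\in J_1\cup J_2$ we have $\ell<v'-v<5\ell$. The bounds on the mean follow from \eqref{llt} and \eqref{g}.

Consider the paths from $v$ to $v'$ that leave $[-\ell,6\ell]$ by time $1/2$. By \eqref{max}, an exit has probability at most $C/\ell$. At the first exit, the path is at distance at least $\ell-1$ from $v'$ and a time at least $1/2$ remains. By \eqref{llt} and \eqref{g}, the remaining kernel is at most $C\ell^{-2}$. Paths that are outside the interval at a time in $[1/2,1]$ are treated in the same way after time reversal. Thus $\E(Z_{0,1}-\bar Z)(v,v')\le C\ell^{-3}$.

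For the variance, choose $\eta$ so that the error in Lemma \ref{l:var} is at most $\ell^{-5}/2$ for small $\beta$. Put
\[
F(r,v):=\one_{[\eta,1]}(r)(\mu G_r)(v)^2,\qquad H(r,v):=\one_{[0,1-\eta]}(r)(G_{1-r}\phi)(v)^2 .
\]
By \eqref{llt} and the identity $\|G_r\phi\|_2=\|\phi G_r\|_2$, we have $\|F\|_1\le\cE(\mu)+o(1)$ and $\|H\|_1\le\cE(\phi)+o(1)$. Moreover,
\[
\mathcal V_1^\eta(\mu,\phi)\le\int_{\tau\le1}\cU(d\tau,dy)\iint F(r,v)H(r+\tau,v+y)\,dr\,dv .
\]
We split the domain into three parts.

If $v$ is at distance at least $\ell/3$ from $J_0$, then $F\le C\ell^{-4}$ by \eqref{g}. This part contributes at most $C\ell^{-4}\|H\|_1$. In the same way, the part where $v+y$ is at distance at least $\ell/3$ from $J_1\cup J_2$ contributes at most $C\ell^{-4}\|F\|_1$. In the remaining part $|y|\ge\ell/3$, so $\cU$ has density at most $C\ell^{-4}$ by Lemma \ref{l:U}(ii). It contributes at most $C\ell^{-4}\|F\|_1\|H\|_1$.
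\end{proof}

\begin{proof}[Proof of Lemma \ref{l:Q}]
For $0<r\le1$, the expansion that led to \eqref{var} gives
\[
\E\|\mu Z_{0,n}P_{n,n+r}\|_2^2=\|\mu P_{0,n+r}\|_2^2+\frac1N\sum_{0<t\le n}f(t)\,a\,u_{N(n+r-t)},
\]
where
\[
f(t):=\frac Na\sum_{0<s\le t}\|\mu P_{0,s}\|_2^2\,U(N(t-s)).
\]
For $s\ge1$ we have $\|\mu P_{0,s}\|_2^2\le C$. Together with $\cE(\mu)\le1$ and Lemma \ref{l:U}(iii), this gives $N^{-1}\sum_{t\le n}f(t)\le Cne^n$.

For $n-1\le t\le n$ we also have $f(t)\le Ce^n$. To see this, use the pointwise bound of Lemma \ref{l:U}(iii) for $s\le1$, where $t-s\ge1$, and the bound on $\bar U$ for $s>1$.

By \eqref{potter}, $a\,u_{Ns}\le C\max\{1,s^{-9/8}\}$. Splitting the sum at $t=n-1$, we obtain
\[
\E\|\mu Z_{0,n}P_{n,n+r}\|_2^2\le Cne^n\,r^{-1/8}.
\]
The norm on the left is nonincreasing in $r$. Hence $Q(\mu Z_{0,n})$ is at most twice the sum of $r^{1/4}\|\mu Z_{0,n}P_{n,n+r}\|_2^2$ over $r=2^j/N\le1$, $j\ge0$. Taking expectations completes the proof.
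\end{proof}

\begin{thebibliography}{99}
\bibitem{BCT} Q. Berger, F. Caravenna and N. Turchi, \emph{Strong disorder for Stochastic Heat Flow and 2D directed polymers}, arXiv:2508.02478.
\bibitem{BL} Q. Berger and H. Lacoin, \emph{The high-temperature behavior for the directed polymer in dimension $1+2$}, Ann. Inst. Henri Poincar\'e Probab. Stat. 53 (2017).
\bibitem{BN} Q. Berger and S. Nakajima, \emph{Sharp behavior of the free energy for the two-dimensional directed polymer model}, arXiv:2605.30707.
\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels, \emph{Regular Variation}, Cambridge University Press, 1989.
\bibitem{BG} T. Bodineau and G. Giacomin, \emph{On the localization transition of random copolymers near selective interfaces}, J. Stat. Phys. 117 (2004).
\bibitem{CSZ17} F. Caravenna, R. Sun and N. Zygouras, \emph{Universality in marginally relevant disordered systems}, Ann. Appl. Probab. 27 (2017).
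\bibitem{CSZ19} F. Caravenna, R. Sun and N. Zygouras, \emph{The Dickman subordinator, renewal theorems, and disordered systems}, Electron. J. Probab. 24 (2019).
\bibitem{CSZ23} F. Caravenna, R. Sun and N. Zygouras, \emph{The critical 2d Stochastic Heat Flow}, Invent. Math. 233 (2023).
\bibitem{Com07} F. Comets, \emph{Weak disorder for low dimensional polymers: the model of stable laws}, Markov Process. Related Fields 13 (2007).
\bibitem{Com17} F. Comets, \emph{Directed Polymers in Random Environments}, Lecture Notes in Math. 2175, Springer, 2017.
\bibitem{CV} F. Comets and V. Vargas, \emph{Majorizing multiplicative cascades for directed polymers in random media}, ALEA 2 (2006).
\bibitem{CZ} C. Cosco and O. Zeitouni, \emph{Moments of partition functions of 2D Gaussian polymers in the weak disorder regime -- I}, arXiv:2112.03767.
\bibitem{DFT} G. Dell'Antonio, R. Figari and A. Teta, \emph{Hamiltonians for systems of $N$ particles interacting through point interactions}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 60 (1994).
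\bibitem{Dur} R. Durrett, \emph{Oriented percolation in two dimensions}, Ann. Probab. 12 (1984).
\bibitem{GQT} Y. Gu, J. Quastel and L.-C. Tsai, \emph{Moments of the 2D SHE at criticality}, Probab. Math. Phys. 2 (2021).
\bibitem{JL} S. Junk and H. Lacoin, \emph{Coincidence of critical points for directed polymers for general environments and random walks}, arXiv:2502.04113.
\bibitem{Lac10} H. Lacoin, \emph{New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$}, Comm. Math. Phys. 294 (2010).
\bibitem{LSS} T. M. Liggett, R. H. Schonmann and A. M. Stacey, \emph{Domination by product measures}, Ann. Probab. 25 (1997).
\bibitem{Nak} M. Nakashima, \emph{Free energy of directed polymers in random environment in $1+1$-dimension at high temperature}, Electron. J. Probab. 24 (2019).
\bibitem{Sato} K. Sato, \emph{L\'evy Processes and Infinitely Divisible Distributions}, Cambridge University Press, 1999.
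\bibitem{Ton} F. L. Toninelli, \emph{Disordered pinning models and copolymers: beyond annealed bounds}, Ann. Appl. Probab. 18 (2008).
\bibitem{Tsai} L.-C. Tsai, \emph{Stochastic heat flow by moments}, arXiv:2410.14657.
\bibitem{Wei16} R. Wei, \emph{On the long-range directed polymer model}, arXiv:1510.02593.
\bibitem{Wei} R. Wei, \emph{Free energy of the Cauchy directed polymer model at high temperature}, arXiv:1706.04530.
\end{thebibliography}
\end{document}
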